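\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\G}{\mathsf G}
\newcommand{\F}{\mathsf F}
\newcommand{\X}{\mathsf X}
\newcommand{\g}{\mathsf g}
\newcommand{\bb}{\mathsf b}
\newcommand{\nn}{\mathsf n}
\newcommand{\CX}{\mathcal X}
\newcommand{\CR}{\mathcal R}
\newcommand{\CF}{\mathcal F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CK}{\mathcal K}
\DeclareMathOperator{\Tr}{Tr}
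\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Integral and fractional periods of higher Berry classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quantization of the higher Berry class $[f]\in H^{d+2}(M,i\RR)$ of a smooth family of gapped states of a $d$-dimensional spin system. The periods of $[f]/2\pi i$ over spheres are integers for all gapped states, invertible or not. For invertible states all periods are rational, with a common denominator depending only on $d$. They are always integers if and only if $d\le 3$: for every $d\ge4$ we construct a family in the trivial phase with a fractional period. An odd prime $p$ occurs in the denominators if and only if $d\ge 2p-2$, and we determine its largest exponent up to $O(\log d)$.
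\end{abstract}

\section{Introduction}

A family of gapped ground states in $d$ dimensions carries a cohomology class $[f]$ of degree $d+2$, which for $d=0$ is the class of the Berry curvature. It was proposed by Kitaev \cite{Kitaev} and expressed through Hamiltonians by Kapustin and Spodyneiko \cite{KSp}. Kapustin and Sopenko \cite{KS} constructed it for smooth families of states with rapidly decaying interactions and proved that it is an invariant of the family. Their construction gives a de Rham class, and they left open the expected quantization for invertible states.

Artymowicz, Kapustin and Sopenko \cite{AKS} proved that $[f]/2\pi i$ is integral for invertible states when $d=1$. They also quantized the two-dimensional Thouless pump, and raised the possibility that all higher Berry classes of invertible states are integral. For $d\ge2$ there is a non-rigorous argument for short-range entangled families over spheres \cite{KSp}. Kubota \cite{Kubota} constructed an $\Omega$-spectrum of invertible Hamiltonians with faster decay, computed its top homotopy groups, and obtained rational classes from the Chern--Dold character. We are not aware of an earlier proof that the periods of the form $f$ of \cite{KS} are quantized for general invertible families in any dimension $d\ge2$.

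In this paper we treat all dimensions. We first show that periods of $[f]/2\pi i$ over spheres are integers for \emph{every} gapped family (Theorem \ref{thm:sphere}). For invertible states the same holds over every closed manifold which is parallelizable away from a point (Theorem \ref{thm:framed}). Hence there is a least positive integer $N_d$ such that $N_d[f]/2\pi i$ has integer periods for all invertible families. Our main result, Theorem \ref{thm:main}, says that
\begin{equation}
N_d=1\iff d\le 3,\qquad\qquad p\mid N_d\iff d\ge 2p-2\quad(p\text{ an odd prime}),
\end{equation}
and that the exponent of an odd prime $p$ in $N_d$ is $d/(2p-2)+O(\log d)$. Thus integrality for invertible states is true up to dimension three and false from dimension four on. The counterexamples have on-site Hilbert spaces of a fixed finite dimension and lie in the trivial phase.

The factor $3$ in dimension four agrees with the conjectural classification of invertible phases by oriented cobordism \cite{Kapustin,WGW,FH,STZ}. There a fractional cubic term in the response is compensated by a gravitational term associated with the $E_8$ state. A chiral index was defined in \cite{Sopenko}, and an $E_8$ state was constructed with infinite-dimensional on-site spaces in \cite{JST}. Our proofs use neither these results nor the conjecture.

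The argument for spheres makes rigorous the flow of Berry curvature to a boundary described in \cite{KSp,flow}. It uses derivations localized near cones, in the spirit of \cite{AKY}. To pass to other manifolds we immerse the punctured parameter space in a sphere and stack the states over each fiber. This is related to configuration space models of stable homotopy \cite{Segal}; Hastings \cite{Hastings} used immersions of physical space for a different purpose. The treatment of $d\le3$ adapts arguments of \cite{KSY,Kubota} to the setting of \cite{KS}. For the counterexamples we couple copies of a free fermion family to a strongly fluctuating $\ZZ/2$ gauge field, so that the gauge-invariant observables form a spin system, as in \cite{CKR}. We must then cancel the dependence of the Berry curvature on the gauge field by local terms, a problem reminiscent of \cite{Luscher}.

We do not determine $N_d$ exactly for $d\ge4$; in particular we do not know whether it can be even. We also do not treat equivariant classes, or non-spherical periods of non-invertible states, which field theory predicts can be fractional already for $d=2$ \cite{AT}.

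Section 2 recalls the framework and introduces localized families. Section 3 deals with spheres, and Section 4 with invertible states. Section 5 constructs the fractional families and proves the main theorem. Two longer arguments are placed in the appendices.

\section{Preliminaries}

\subsection{Chains and automorphisms}

We use the framework of \cite{KS}. A spin system consists of finite-dimensional Hilbert spaces $\mathcal V_j$, $j\in\ZZ^D$, whose dimensions may be unbounded and may equal one. A system on a Delone set is brought to this form by grouping the sites in each cube $j+(-1,0]^D$. Summing the components of chains over these cubes shows that the Berry class is unchanged. Usually $D$ is the physical dimension $d\ge1$; larger $D$ is needed only in Section \ref{sec:low} and Appendix \ref{app:homotopy}.

An observable $A$ is almost local if all the seminorms
\[
\|A\|_{j,\alpha}=\sup_{r\ge0}\,(1+r)^\alpha\inf\{\|A-B\|: B\text{ is supported in the ball }B_j(r)\}
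\]
are finite. We write $\tr$ for the tracial state. A $q$-chain is a skew-symmetric collection $\bb_{j_0\ldots j_q}$ of traceless anti-self-adjoint observables such that $\|\bb_{j_0\ldots j_q}\|_{j_0,\alpha}$ is bounded for each $\alpha$. Its components decay faster than any power of $\diam\{j_0,\ldots,j_q\}$. The boundary $\p$ sums over the first index, and the boundary of a $0$-chain is the derivation $\sum_j[\bb_j,\cdot]$. All derivations below are of this form. Chains and derivations form a differential graded Lie algebra, the Noether complex, with an explicit contracting homotopy $h$.

A derivation $\X$ preserves a state $\psi$ if $\psi\circ\X=0$, and a chain preserves $\psi$ if its components do. A pure state is gapped if it is a gapped ground state of some derivation. We use the following result of \cite[Section 4.1]{KS}. If $\psi$ is gapped, the subcomplex preserving $\psi$ is exact, and on its cycles $\p$ has a right inverse
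\begin{equation}
h^\psi=t\circ h+\mathcal I\circ\{\mathsf h,\cdot\}.
\end{equation}
Here $\mathsf h$ is a fixed $0$-chain, and $t,\mathcal I$ are chain maps which act on each component separately, with bounds in $\|\cdot\|_{j,\alpha}$ uniform in $j$.

A continuous path of derivations $\X(s)$ generates automorphisms $\alpha_\X(s)$ by $\dot\alpha_\X=\alpha_\X\circ\X$. The endpoint $\beta=\alpha_\X(1)$ is a locally generated automorphism (LGA). A smooth family of LGAs is one whose generator depends smoothly on parameters. By \cite[Appendix E]{KS}, LGAs obey bounds in $\|\cdot\|_{j,\alpha}$ uniform in $j$, and
\begin{equation}\label{eq:lga}
\beta^{-1}d\beta=\int_0^1\beta^{-1}\alpha_\X(s)\big(d\X(s)\big)\,ds .
\end{equation}
Differentiation shows that
\begin{equation}\label{eq:quot}
\alpha_\X\alpha_{\mathsf Y}^{-1}\ \text{ is generated by }\ \alpha_{\mathsf Y}(\X-\mathsf Y).
\end{equation}

We write $\psi\beta$ for $\psi\circ\beta$. A family of states over a manifold $M$ is smooth if it has a connection, that is, a derivation-valued $1$-form $\G$ with $d\psi(A)=\psi(\G(A))$. Connections can be glued by partitions of unity. All families below are smooth. A state is in the trivial phase if it is obtained from a factorized pure state by an LGA. It is invertible if its stack with some other state is in the trivial phase. Invertible states are gapped \cite{AKS}.

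\subsection{Localization near cones}

Let $Z_k=\{x_1=\dots=x_k=0\}\subset\RR^D$, and for $k\geq1$ let $Z_k^\pm=Z_{k-1}\cap\{\pm x_k\ge0\}$.

\begin{definition}
A chain $\bb$ is \emph{negligible} on a cone $Z$ if there is $\epsilon>0$ such that, for every $\alpha$,
\[
\sup_{j_1,\ldots,j_q}\|\bb_{j_0\ldots j_q}\|_{j_0,\alpha}=O(|j_0|^{-\infty})\quad\text{on the set }\dist(j_0,Z)\le\epsilon|j_0|.
\]
A derivation $\X$ is negligible if $h(\X)$ is. For forms on $M$ we require this locally uniformly, for all derivatives. An object has \emph{type $k$} if it is negligible on $Z_k$, and \emph{type $(k,\pm)$} if it is negligible on $Z_k^\mp$. A family of LGAs, or of states, has a given type if it has a generator, or a connection, of that type.
\end{definition}

A family of type $k$ is effectively $k$-dimensional. For $D=d$, type $d$ is no restriction. Each of the types $(k,\pm)$ implies type $k$, and a chain or derivation has both exactly when it has type $k-1$. A derivation of type $0$ is the commutator with an almost local observable, so an LGA of type $0$ is conjugation by an almost local unitary.

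\begin{lemma}\label{lma:types}
(a) Each type is preserved by $d,\p,h,h^\psi$, by smooth families of LGAs, and by the bracket with an arbitrary element.

(b) Families of LGAs of a given type are closed under products, inverses, and conjugation by arbitrary smooth families of LGAs. The form $\beta^{-1}d\beta$ has the type of $\beta$.

(c) A $0$-chain $\bb$ of type $k\ge1$ is the sum of its restrictions $\bb_+$ to $\{x_k>0\}$ and $\bb_-$ to $\{x_k\le0\}$, which have types $(k,+)$ and $(k,-)$. A family of LGAs of type $k$ is a product $\beta_+\beta_-$ of families of these types.
\end{lemma}

\begin{proof}
(a) LGAs, $t$ and $\mathcal I$ act componentwise with uniform bounds. Derivatives of $\beta(\bb)$ involve only additional brackets with $\beta^{-1}d\beta$. For $\p$, $h$, $h\p$ and brackets, the defining formulas (see \cite[Appendices C, D]{KS}) bound the seminorm of an output component with first index $j_0$ by
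\[
C\sum_i(1+|i-j_0|)^{-n}\sup\|\bb_{i\ldots}\|_{i,\alpha'},
\]
where $n$ is arbitrary and $C,\alpha'$ depend on $n$ and the seminorm. Suppose $\dist(j_0,Z)\le\epsilon|j_0|/3$, with $\epsilon\le1$. The terms with $|i-j_0|\le\epsilon|j_0|/3$ are small by negligibility, and the others by the choice of $n$.

(b) Use (a), (\ref{eq:lga}) and (\ref{eq:quot}), and note that $\gamma\alpha_\X\gamma^{-1}$ is generated by $\gamma(\X)$.

(c) If $x_k(j)>0$, then $\dist(j,Z_k^-)=\dist(j,Z_k)$, and similarly on the other side. If $\beta$ is generated by $\p\bb$, let $\beta_-$ be generated by $\p\bb_-$. By (\ref{eq:quot}), $\beta_+=\beta\beta_-^{-1}$ has type $(k,+)$.
\end{proof}

\subsection{Higher Berry forms}

Let $\psi$ be a family of gapped states. By a \emph{solution} for $\psi$ we mean a connection $\G$, with curvature $\F=d\G+\frac12\{\G,\G\}$, together with $(q+2)$-forms $\g^{(q)}$ valued in $q$-chains preserving $\psi$, such that
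\begin{equation}\label{eq:MC}
\F=-\p\g^{(0)},\qquad \nabla\g^{(q)}+\frac12\sum_{r+s=q-1}\{\g^{(r)},\g^{(s)}\}=-\p\g^{(q+1)} .
\end{equation}
Here $\nabla=d+\{\G,\cdot\}$. These are the Maurer--Cartan equations of \cite[Section 4.3]{KS}. At each step the left side is a cycle preserving $\psi$, provided the earlier equations hold. Taking expectations gives
\begin{equation}\label{eq:descent}
d\langle\g^{(q)}\rangle_\psi=-\langle\p\g^{(q+1)}\rangle_\psi .
\end{equation}
A smooth family of LGAs $\beta$ transforms a solution for $\psi$ into the solution $\beta^{-1}(\G)+\beta^{-1}d\beta$, $\beta^{-1}(\g^{(q)})$ for $\psi\beta$, with the same expectations $\langle\g^{(q)}\rangle$.

\begin{lemma}\label{lma:extend}
A family of gapped states of a given type has a solution of that type. If the family has a stronger type near a closed set, the solution can be chosen to have that type there. A solution meeting these requirements near another closed set can be extended, without change near that set.
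\end{lemma}

\begin{proof}
Locally $\psi=\psi_0\beta$ by parallel transport. Then $\beta^{-1}h^{\psi_0}\beta$ inverts $\p$ on cycles preserving $\psi$, and it preserves every type. Construct $\G,\g^{(0)},\g^{(1)},\ldots$ in turn. At each step there are local choices with the required properties, and these properties survive convex combinations with smooth coefficients. Glue the choices by a partition of unity, keeping the given one near the closed set where it is prescribed.
\end{proof}

For a bounded skew-symmetric function $\varphi$ of $q+1$ sites, put
\[
\bb[\varphi]=\frac1{(q+1)!}\sum\bb_{j_0\ldots j_q}\varphi(j_0,\ldots,j_q).
\]
If $\varphi\ne0$ implies $\dist(j_0,Z)\le C\diam\{j_0,\ldots,j_q\}$, the sum converges absolutely for chains negligible on $Z$. For such chains $(\p\bb)[\varphi]=\bb[\delta\varphi]$, where $\delta$ is the simplicial coboundary.

Define partitions $(A_0^k,\ldots,A^k_k)$ of $\RR^D$ by
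\[
A^0_0=\RR^D,\qquad A^k_k=\{x_k>0\},\qquad A_i^k=A_i^{k-1}\cap\{x_k\le0\}\quad(i<k).
\]
The cocycle $\varphi_k=\det\big(\chi_{A^k_i}(j_l)\big)_{i,l=0}^k$ satisfies the support condition for $Z_k$. For a solution of type $k$ put
\begin{equation}
f_k=\langle\g^{(k)}[\varphi_k]\rangle_\psi\in\Omega^{k+2}(M,i\RR).
\end{equation}
This form is closed by (\ref{eq:descent}). Extending two solutions over $M\times[0,1]$ shows that $[f_k]$ depends only on the family and is invariant under homotopies of type $k$. It is natural in $M$, additive under stacking, zero for constant families, and unchanged by smooth families of LGAs.

For $k=D=d$ our partition is the cone over a triangulation of $S^{d-1}$ as the boundary of a simplex. Thus $[f_d]$ is the higher Berry class $[f]$ of \cite{KS}, up to the choice of orientation.

\section{Periods over spheres}

\subsection{Dimensional reduction}\label{sec:reduction}

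\begin{lemma}\label{lma:both}
A family of gapped states which has both types $(k,+)$ and $(k,-)$ has type $k-1$.
\end{lemma}

\begin{proof}
Let $\G_\pm$ be connections of the two types. Their difference preserves the family and has type $k$. As in Lemma \ref{lma:extend}, it equals $\p\bb$, where $\bb$ has type $k$ and preserves the family. Then $\G_+-\p\bb_+=\G_-+\p\bb_-$ is a connection of both types.
\end{proof}

Let $B$ be a closed ball, and let $\psi$ be a family of gapped states of type $k\ge1$ over $B$, equal to a fixed state $\omega$ near $\p B$. Parallel transport along segments from a point $*\in\p B$ gives $\psi=\omega\beta$ with $\beta$ of type $k$. Factor $\beta=\beta_+\beta_-$ and set
\begin{equation}\label{eq:phi}
\phi=\omega\beta_+=\psi\beta_-^{-1}.
\end{equation}
This family has type $(k,+)$, and $\phi_*=\omega$. Near $\p B$ it also equals $\omega\beta_-^{-1}$, so there it has type $k-1$ by Lemma \ref{lma:both}.

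\begin{prop}\label{prop:reduction}
If $\dim B=k+2$, then $\int_Bf_k(\psi)=\pm\int_{\p B}f_{k-1}(\phi)$.
\end{prop}

\begin{proof}
Let $\varphi^-$ equal $\varphi_{k-1}$ when all arguments lie in $\{x_k\le0\}$, and zero otherwise. Put $\varphi^+=\varphi_{k-1}-\varphi^-$. These cochains satisfy the support condition for $Z_k^-$ and $Z_k^+$ respectively. Expanding the determinant gives $\delta\varphi^-=(-1)^k\varphi_k=-\delta\varphi^+$. Hence, for a solution of type $(k,\pm)$, the form $\eta_\pm=\langle\g^{(k-1)}[\varphi^\mp]\rangle$ is defined, and
\[
d\eta_\pm=\pm\varsigma f_k
\]
with a sign $\varsigma$ depending only on $k$. For a solution of type $k-1$ we have $\eta_++\eta_-=f_{k-1}$.

Take a solution of type $k$ for $\psi$ which vanishes near $\p B$, and transform it by $\beta_-^{-1}$. The result is a solution for $\phi$ with the same form, which we call $f'_k$. Near $\p B$ it has type $(k,-)$ and all its $\g^{(q)}$ vanish, so $\eta'_-=0$ there. Take a second solution for $\phi$, marked by two primes, which has type $(k,+)$ everywhere and type $k-1$ near $\p B$.

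By Lemma \ref{lma:extend}, the two are joined by a solution over $B\times[0,1]$ which has type $k$, and has type $(k,-)$ near $\p B\times[0,1]$. Its form $f_k$ is closed, and on $\p B\times[0,1]$ equals $-\varsigma\,d\eta_-$. By Stokes' theorem,
\[
\int_Bf'_k=\int_Bf''_k+\varsigma\int_{\p B}(\eta''_--\eta'_-)=\varsigma\int_{\p B}(\eta''_++\eta''_-)=\varsigma\int_{\p B}f''_{k-1}.\qedhere
\]
\end{proof}

\subsection{Integrality}

\begin{theorem}\label{thm:sphere}
For every family of gapped states of type $k$ over $S^{k+2}$, one has $\int f_k\in2\pi i\ZZ$. In particular, for any family of gapped states in $d$ dimensions, the periods of $[f]/2\pi i$ over maps $S^{d+2}\to M$ are integers.
\end{theorem}

\begin{proof}
Pull the family back to a ball by a degree-one map collapsing a collar of the boundary. Proposition \ref{prop:reduction} and induction then reduce the statement to $k=0$.

For $k=0$ the connection is a smooth $1$-form with values in traceless almost local observables. Thus $d+\G$ is a unitary connection on the trivial bundle whose fiber is the GNS space of one state of the family. Parallel transport shows that every state of the family is represented by a line in this space. The line is unique because the representation is irreducible. These lines form a parallel line bundle with curvature $\langle\F\rangle_\psi$. Since $f_0=-\langle\F\rangle_\psi$, its integral lies in $2\pi i\ZZ$.
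\end{proof}

\begin{remark}
If $M$ is $d$-connected, then $\pi_{d+2}(M)\to H_{d+2}(M)$ is onto. So in this case $[f]/2\pi i$ is integral for all gapped families.
\end{remark}

\section{Families of invertible states}

Let $M$ be connected. We may stack an invertible family with the inverse of one of its members and then apply a fixed LGA, without changing $[f]$. So in this section we assume that the family passes through a factorized state $\omega$, given by unit vectors $\Omega_j\in\mathcal V_j$.

\subsection{Transfer along an immersion}

\begin{theorem}\label{thm:framed}
Let $N$ be a closed connected oriented $(d+2)$-manifold whose complement of a point is parallelizable. For every family of invertible states over $N$, one has $\int_Nf\in2\pi i\ZZ$.
\end{theorem}

\begin{proof}
After a homotopy, $\psi=\omega$ on an open ball $B$ around a point $*$. An open parallelizable $n$-manifold immerses in $\RR^n$ \cite{Hirsch}. So there is an orientation-preserving immersion $\iota:N\setminus*\to\RR^{d+2}\subset S^{d+2}$. Cover $N\setminus B$ by open sets $U_1,\ldots,U_R$, relatively compact in $N\setminus *$, on each of which $\iota$ is injective. Choose smooth real functions $u_r$ supported in $U_r$, with $\sum_r u_r^2=1$ on $N\setminus B$.

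Take copies $0,1,\ldots,R$ of the system, with $\psi$ on copy $0$ and $\omega$ on the others. For $v\perp\Omega_j$, let $v^{(r)}$ be the product vector at site $j$ with $v$ in copy $r$ and $\Omega_j$ elsewhere. Let $v$ run over an orthonormal basis of $\Omega_j^\perp$, and apply the on-site unitaries
\[
\exp\Big(\frac\pi2\sum_{r\ge1}\sum_v u_r\big(|v^{(r)}\rangle\langle v^{(0)}|-|v^{(0)}\rangle\langle v^{(r)}|\big)\Big).
\]
They form a smooth family of LGAs fixing the factorized state, and over $N\setminus B$ they send $v^{(0)}$ to $\sum_r u_rv^{(r)}$. The resulting family $\tilde\psi$ has the same class as $\psi$. Put $I(m)=\{r:m\in U_r\}$. Near each point $m$, all copies outside $I(m)$ are in the state $\omega$.

There is a solution for $\tilde\psi$ which, near each $m$, involves only the copies in $I(m)$. Indeed, in each step of the proof of Lemma \ref{lma:extend}, apply to the local choice near $m$ the partial expectation in $\omega$ over the other copies, and remove the trace. This operation commutes with $\p$ and fixes the left side of the equation being solved. It takes connections to connections, and chains preserving $\tilde\psi$ to such chains. Since $I(m')\supseteq I(m)$ for $m'$ near $m$, the required property holds on a neighborhood and survives gluing. The solution has compact support in $N\setminus*$.

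The sets $I(m)$ for different $m$ in one fiber of $\iota$ are disjoint. For $s\in S^{d+2}$, define $\Psi_s$ by placing the restriction of $\tilde\psi_m$ on the copies $I(m)$, for each $m\in\iota^{-1}(s)$, and $\omega$ on the remaining copies. Locally in $s$, this is a stack of finitely many smooth families, one for each sheet meeting the compact set $\bigcup_r\overline U_r$. The sum of our solution over the sheets is therefore a solution for $\Psi$, and $f(\Psi)=\iota_*f(\tilde\psi)$. The family $\Psi$ is factorized near $\infty$, so all its states are gapped. By Theorem \ref{thm:sphere},
\[
\int_Nf(\psi)=\int_{S^{d+2}}f(\Psi)\in2\pi i\ZZ.\qedhere
\]
\end{proof}

\subsection{Bounds on the denominators}

We write $v_p$ for the $p$-adic valuation.

\begin{corollary}\label{cor:upper}
There is a least positive integer $N_d$ such that $N_d[f]/2\pi i$ has integer periods for all families of invertible states in $d$ dimensions. It satisfies $v_2(N_d)\le\lceil d/2\rceil+3$. For odd $p$, it satisfies $v_p(N_d)\le\lceil\frac{d+3}{2p-2}\rceil+1$, and $v_p(N_d)=0$ if $d<2p-2$.
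\end{corollary}

\begin{proof}
A closed connected stably framed manifold is parallelizable away from a point. By Theorem \ref{thm:framed} and the Pontryagin--Thom isomorphism, $[f]/2\pi i$ is integral on the image of $\pi^s_{d+2}(M)\to H_{d+2}(M)$.

Mathew \cite[Theorem 1.3]{Mathew} proved the following for a connective spectrum and $n>0$. The cokernel of $\pi_n\to H_n$ has $2$-exponent at most $\lceil\frac{n-1}2\rceil+3$, and $p$-exponent at most $\lceil\frac{n+2}{2p-2}\rceil+1$ for odd $p$. Apply this to $\Sigma^{-1}\Sigma^\infty M$ with $n=d+1$.

Now let $p$ be odd and $d<2p-2$. In the Atiyah--Hirzebruch spectral sequence, the differentials leaving $H_{d+2}(M)$ land in subquotients of $\widetilde H_{d+1-q}(M,\pi^s_q)$ with $1\le q\le d$. The first $p$-torsion in the stable stems is $\ZZ/p$ in degree $2p-3$. So the only possible $p$-primary differential occurs for $q=d=2p-3$. It is dual to the Steenrod power $P^1$ on $H^1(M,\ZZ/p)$, which vanishes by instability. In particular only finitely many primes contribute, and $N_d$ exists.
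\end{proof}

\subsection{Dimensions at most three}\label{sec:low}

An \emph{enlargement} of a system embeds $\ZZ^D$ in some $\ZZ^{D'}$ by the first coordinates and stacks with a factorized state. We continue to write $\omega$ for the enlarged factorized state. Enlargement preserves types and the forms $f_k$. To make enlargements a directed set, fix at every site of $\bigcup_D\ZZ^D$ a countable supply of pointed Hilbert spaces of each finite dimension, and use finitely many at each site.

For a fixed system, consider the families of type $k$ whose members are of the form $\omega\beta$ with $\beta$ of type $k$. They form a sheaf on the category of manifolds. By \cite[Proposition 2.17]{MW}, such a sheaf has a representing CW complex: homotopy classes of maps into it, also relative ones, correspond to smooth homotopy classes of families. Let $\CX_k$ be the union of these complexes over all enlargements. It is connected. A map to $\CX_k$ from a finite complex corresponds to a family over a manifold thickening of that complex. Hence $[f_k]/2\pi i$ defines a homomorphism $H_{k+2}(\CX_k)\to\RR$.

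The following statement is proved in Appendix \ref{app:homotopy}. It is the analog of Kubota's computation \cite{Kubota}.

\begin{prop}\label{prop:vanish}
$\pi_n(\CX_k)=0$ for $n\ge1$ and $|n-k|\le1$.
\end{prop}

On two copies of a system, let $\sigma_t$ be conjugation by $\bigotimes_j\exp(i\pi t(1-S_j)/2)$, where $S_j$ exchanges the copies at site $j$. This path joins the identity to the exchange and fixes $\omega\otimes\omega$. Since $(\omega\otimes\omega)\beta\sigma_t=(\omega\otimes\omega)\sigma_t^{-1}\beta\sigma_t$, it gives homotopies of the same type as $\beta$.

\begin{theorem}\label{thm:low}
For $d\le3$ and every family of invertible states, $[f]/2\pi i$ has integer periods.
\end{theorem}

\begin{proof}
For $d\le2$, the space $\CX_d$ is $(d+1)$-connected. The Hurewicz theorem and Theorem \ref{thm:sphere} then apply.

Let $d=3$ and $A=\pi_1(\CX_3)$. Since $\pi_2,\pi_3,\pi_4$ vanish, the sequence
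\[
\pi_5(\CX_3)\to H_5(\CX_3)\to H_5(BA)\to0
\]
is exact. By Theorem \ref{thm:sphere}, the periods modulo $\ZZ$ define a class $\bar f\in H^5(BA,\RR/\ZZ)$.

For finite subcomplexes $K_1,K_2\subset\CX_3$ containing the base point, stacking gives a map $K_1\times K_2\to\CX_3$. On each axis it is homotopic to the inclusion, by $\sigma_t$. So $A$ is abelian, and the map induces addition on fundamental groups. The Berry class is additive under stacking, and $H_5(\CX_3\times\CX_3)\to H_5(BA\times BA)$ is onto. Therefore $\bar f$ is primitive.

It follows that on a finitely generated subgroup of $A$, the class $\bar f$ is the sum of its restrictions to the cyclic summands. On $\ZZ$ it vanishes. On $\ZZ/n$ it is a class $uc^3\in H^6(B\ZZ/n,\ZZ)$, where $c$ generates $H^2$. Primitivity says $3u(c_1^2c_2+c_1c_2^2)=0$ on the product of two copies, whence $3u=0$ in $\ZZ/n$. Thus $3\bar f=0$, and $N_3$ divides $3$. But $v_3(N_3)=0$ by Corollary \ref{cor:upper}.
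\end{proof}

\section{Families with fractional periods}

Put $\ell=\lfloor d/2\rfloor+1$. For even $d$, let $M=\CP^\ell$ and $\xi=[L]-1\in K^0(M)$, where $L$ is the tautological line bundle. For odd $d$, let $M=SU(\ell+1)$, and let $\xi\in K^1(M)$ be the class of the inclusion into $U(\ell+1)$. In both cases $M$ is simply connected. The base point $m_0$ is $[1:0:\dots:0]$ or the identity.

Write $\ch_{d+2}$ for the component of the Chern character in $H^{d+2}$. The class $\ch_{d+2}(\xi)$ has a period $\pm1/\ell!$. This is clear for even $d$. For odd $d$, use the cycle $S^1\times\CP^\ell\to M$ which sends $z$ and a rank-one projection $\pi$ to $(1+(z-1)\pi)\operatorname{diag}(z^{-1},1,\ldots,1)$. On this cycle, $\xi$ is the product of $[L]-1$ with a generator of $K^1(S^1)$.

We will construct a family of states of a spin system whose class is a power of two times $\pm2\pi i\ch_{d+2}(\xi)$.

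\subsection{One-particle families in a gauge field}

Let $E$ be the set of edges $\{i,j\}\subset\ZZ^d$ with $|i-j|_\infty=1$. A gauge field is an element $a\in(\ZZ/2)^E$, and $\Delta_e$ denotes the change of a function of $a$ when the value on $e$ is flipped. Let $\CK=\ell^2(\ZZ^d)\otimes\CC^N$, and let $\chi_j$ be the projection onto site $j$.

Let $\CR$ be the algebra of operator-valued functions $a\mapsto T_a$ on $\CK$ with the following properties. The matrix elements are continuous in $a$, and uniformly in $a$ they satisfy
\begin{equation}\label{eq:R}
T_a(x,y)=O(|x-y|^{-\infty}),\qquad \Delta_eT_a(x,y)=O\big((|x-y|+\dist(x,e))^{-\infty}\big).
\end{equation}
Moreover $T_{a+\delta\lambda}=(-1)^\lambda T_a(-1)^\lambda$ for all $\lambda:\ZZ^d\to\ZZ/2$. The weighted Schur norms expressing (\ref{eq:R}) are submultiplicative up to constants, so linear differential equations can be solved in $\CR$.

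A one-particle chain is a skew-symmetric collection of anti-self-adjoint $T_{j_0\ldots j_q}\in\CR$ satisfying (\ref{eq:R}) with $|x-y|$ replaced by $\diam\{x,y,j_0,\ldots,j_q\}$. Its components are trace class. Boundaries and brackets are defined as before, with anti-self-adjoint elements of $\CR$ in place of derivations.

Let $P$ be a smooth family of self-adjoint projections in $\CR$. A connection for $P$ is an anti-self-adjoint $1$-form $\Theta$ with $dP+[\Theta,P]=0$. One choice is $\Theta=[P,dP]$, with curvature $(dP)^2$. Put $\tilde\chi_j=P\chi_jP+(1-P)\chi_j(1-P)$. Since $\sum_j\tilde\chi_j=1$, the subcomplex commuting with $P$ has the contracting homotopy
\begin{equation}\label{eq:onehomotopy}
T\longmapsto\frac12\sum_i(-1)^i\big(\tilde\chi_{j_i}T_{j_0\ldots\hat\jmath_i\ldots j_{q+1}}+T_{j_0\ldots\hat\jmath_i\ldots j_{q+1}}\tilde\chi_{j_i}\big).
\end{equation}
So (\ref{eq:MC}) has a solution $\Theta,g^{(q)}$ with $g^{(q)}$ commuting with $P$. Define
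\[
\kappa(P_a)=\Tr\big(P_a\,g_a^{(d)}[\varphi_d]\big).
\]
The same definition applies to a single family of projections with rapidly decaying matrix elements, without a gauge field.

\begin{lemma}\label{lma:kappa}
The form $\kappa(P_a)$ is closed. Its class does not depend on the solution or on $a$, is homotopy invariant, and is additive under direct sums. The form $\Tr g_a^{(d)}[\varphi_d]$ is exact.
\end{lemma}

\begin{proof}
The functional $\Tr(P\,\cdot)$ vanishes on commutators of chains commuting with $P$, and $d\Tr(PT)=\Tr(P\nabla T)$. So (\ref{eq:descent}) holds, and extension over $M\times[0,1]$ gives independence of the solution and homotopy invariance. Additivity is clear. The last assertion is the case of the constant projection $1$, for which zero is also a solution.

Moving the apex of the partition changes $\varphi_d$ by the coboundary of the usual prism cochain. This cochain is supported on tuples whose distance to the origin is at most $C(1+\diam)$. Hence the class does not depend on the apex. By (\ref{eq:R}), changing $a$ at distances greater than $r$ from the apex changes $\kappa$ by $O(r^{-\infty})$, uniformly in the apex. Given $a,a'$, choose a third field which agrees with them on two disjoint balls of radius $r$. Then the periods for $a$ and $a'$ differ by $O(r^{-\infty})$, so they are equal.
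\end{proof}

The next statement is proved in Appendix \ref{app:gauge}.

\begin{prop}\label{prop:gauged}
For some $N$ there is a smooth family $P$ of projections in $\CR$, parameterized by $M$, such that $P$ at $m_0$ is on-site and independent of $a$, and $[\kappa(P_a)]=\pm2\pi i\,n\ch_{d+2}(\xi)$ with $n$ a power of two.
\end{prop}

\subsection{The Berry curvature of the Fermi sea}

The forms $\CF_j(a)=\Tr(\chi_jP_a(dP_a)^2)$ are gauge invariant and depend almost locally on $a$. The sum $\Delta_e\CF:=\sum_j\Delta_e\CF_j$ converges. It equals $\Tr(P'(dP')^2-P(dP)^2)$ for two families of projections whose difference is a smooth family of trace-class operators. This is, up to sign, the curvature of their relative determinant line bundle. So it is closed and has periods in $2\pi i\ZZ$.

\begin{lemma}\label{lma:cancel}
In Proposition \ref{prop:gauged} one may assume that $\Delta_e\CF(a)$ is exact for all $e$ and $a$.
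\end{lemma}

\begin{proof}
For odd $d$ we have $H^2(M,\RR)=0$. For even $d$, put $\nu_e(a)=\frac1{2\pi i}\int_{\CP^1}\Delta_e\CF(a)$. These integers are bounded and gauge invariant. They depend almost locally on $a$, uniformly in $e$. Being integers, they depend only on the values of $a$ within a fixed distance of $e$.

Enumerate $E$. Let $a_{<e}$ be the field obtained from $a$ by setting to zero its values on $e$ and all later edges. Identifying $a_e$ with $0$ or $1$, put $w_e(a)=a_e\nu_e(a_{<e})$. If $a$ has finite support, telescoping gives
\[
\sum_ew_e(a)=\frac1{2\pi i}\int_{\CP^1}\sum_j\big(\CF_j(a)-\CF_j(0)\big).
\]
Hence $\sum_{e'}\Delta_ew_{e'}=\nu_e$ for such $a$, and by locality for all $a$. Averaging over gauge transformations gives gauge-invariant, bounded, finite-range functions $\bar w_e$ with the same property. Each average involves boundedly many vertices, so $2^r\bar w_e$ is integer-valued for some $r$ independent of $e$.

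For each $s\in\ZZ$ there is a smooth family $\pi_s$ of rank-one projections on $\CC^{\ell+1}$ with $\frac1{2\pi i}\int_{\CP^1}\Tr\pi_s(d\pi_s)^2=s$, and all these families can be taken to agree at $m_0$. For example, raise the homogeneous coordinates or their conjugates to the power $|s|$, and use the constant family for $s=0$. Take $2^r$ copies of $P$. For each edge $e$, add a summand $\CC^{\ell+1}$ at one of its endpoints, with the projection $\pi_s$ for $s=-2^r\bar w_e(a)$.

The new family belongs to $\CR$, and its forms $\Delta_e\CF$ have zero period over $\CP^1$, so they are exact. An on-site family has a solution with $g^{(q)}=0$ for $q\ge1$. Thus $[\kappa]$ is multiplied by $2^r$.
\end{proof}

Fix a metric on $M$ and put $\CA_j=d^*\mathrm{Gr}\,\CF_j$, where $\mathrm{Gr}$ is the Green operator of the Hodge Laplacian. These imaginary $1$-forms are gauge invariant and depend almost locally on $a$. Since $dd^*\mathrm{Gr}$ is the identity on exact forms,
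\begin{equation}\label{eq:cancel}
\sum_j\Delta_e(\CF_j-d\CA_j)=0\qquad\text{for all }e,a.
\end{equation}

\subsection{The spin system}

Consider fermions $c_x$ with one-particle space $\CK$, together with a qubit on each edge. Functions of $a$ act diagonally on the qubits, and $X_e$ flips $a_e$. Let $\Pi_j$ be the fermion parity at site $j$, normalized to be $+1$ on the Fock vector defined by $P_{m_0}$. The gauge transformations are generated by $\Gamma_j=\Pi_j\prod_{e\ni j}X_e$.

Choose a Majorana operator $\mu_j$ at each site, and for $e=\{i,j\}$ put
\[
V_e=\tfrac12(1+X_e)+\tfrac12(1-X_e)\,\sqrt{-1}\,\mu_i\mu_j .
\]
This unitary commutes with every $X_{e'}$. It conjugates $\Pi_i,\Pi_j$ to $\Pi_iX_e,\Pi_jX_e$ and commutes with the other parities. Arranging the $V_e$ in finitely many layers of disjoint edges gives a finite-depth circuit which takes each $\Gamma_j$ to $\Pi_j$.

Apply this circuit to a gauge-invariant observable and then restrict to $\Pi_j=1$ at every site. This defines a $*$-homomorphism $\rho$ from gauge-invariant almost local observables to the almost local observables of an ordinary spin system. Its space $\mathcal V_j$ is the subspace $\Pi_j=1$ of the Fock space at $j$, tensored with the qubits assigned to $j$. The map $\rho$ increases supports by a bounded distance, and its image contains all local observables. We use two further properties.

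First, consider the product of the Fock state of $P_{m_0}$ with the qubit state $X_e=1$. Every $V_e$ fixes it, so it descends to a factorized pure state $\omega$ of the spin system.

Second, if a gauge-invariant observable $O$ is diagonal in $a$, then $\tr\rho(O)$ is the normalized trace of $O$ over all fermions and qubits. Indeed, for local $O$, the number $\tr\rho(O)$ is the normalized trace of $O\prod_{j\in S}(1+\Gamma_j)$ for a large finite set $S$. Every nonempty product of the $\Gamma_j$ flips some edge, and so contributes zero.

\begin{theorem}\label{thm:example}
There is a smooth family of states in the trivial phase, parameterized by $M$, on a $d$-dimensional spin system with on-site spaces of fixed finite dimension, such that
\[
[f]=\pm2\pi i\,n\ch_{d+2}(\xi)
\]
with $n$ a power of two.
\end{theorem}

\begin{proof}
Take $P$ as in Lemma \ref{lma:cancel}. Let $\Theta=[P,dP]$, and let $g^{(q)}$ be the solution obtained from (\ref{eq:onehomotopy}). Then $\Tr(Pg_j^{(0)})=-\CF_j$.

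For $T\in\CR$, let $\widehat T=\sum_{x,y}c_x^*T_a(x,y)c_y$. This is a gauge-invariant observable when $T$ is a component of a chain, and it defines a derivation in general. The map $T\mapsto\widehat T$ preserves commutators. We apply $\rho$ to all such expressions without changing notation. Define
\[
\G=\widehat\Theta-\sum_j\CA_j,\qquad\text{with curvature}\qquad\F=\widehat{(dP)^2}-\sum_jd\CA_j .
\]
For a chain $T$ commuting with $P$, put $\nn(T)=\widehat T-\Tr(P_aT_a)$. Functions of $a$ commute with all these operators. Together with the two trace identities in the proof of Lemma \ref{lma:kappa}, this shows that $\nn$ intertwines brackets, $\nabla$, and the boundary of $q$-chains for $q\ge1$. For $q=0$ we have
\begin{equation}\label{eq:first}
\p\nn(g^{(0)})=-\widehat{(dP)^2}+\sum_j\CF_j=-\F,
\end{equation}
because by (\ref{eq:cancel}) the sum $\sum_j(\CF_j-d\CA_j)$ is the zero derivation. Thus $\G,\nn(g^{(q)})$ satisfy (\ref{eq:MC}). Subtracting the trace from each component preserves these equations and gives chains $\g^{(q)}$.

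For a path $c$ from $m_0$ to $m$, let $\Psi_c$ be the parallel transport of $\omega$ with respect to $\G$. We claim that
\begin{equation}\label{eq:kill}
\Psi_c\big(\nn(T)^*\nn(T)\big)=0
\end{equation}
for every component $T$ of a chain commuting with $P_m$. Transport $T$ backwards along $c$ by solving $\nabla T=0$ in $\CR$. It continues to commute with $P$, and $\nabla\nn(T)=0$. So the expectation in (\ref{eq:kill}) is constant along the path. At $m_0$ it vanishes, because for each $a$ the operator $\nn(T)$ annihilates the Fock vector of $P_{m_0}$. This proves the claim.

By (\ref{eq:first}) and (\ref{eq:kill}), the curvature at $m$ preserves $\Psi_c$. Now let $c(u,s)$ be a homotopy of paths with fixed endpoints, and let $\beta_s$ be the transport up to time $s$. Formula (\ref{eq:lga}) and integration by parts give
\[
\p_u\beta_1=\int_0^1\beta_s\circ\F(\p_uc,\p_sc)\circ\beta_s^{-1}\beta_1\,ds .
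\]
Hence $\omega\beta_1$ is independent of $u$. As $M$ is simply connected, $\Psi_c$ depends only on $m$. We obtain a smooth family $\Psi$ in the trivial phase with connection $\G$, and by (\ref{eq:kill}) the chains $\g^{(q)}$ form a solution for it.

Finally, the normalized fermionic trace of $\widehat T$ is $\frac12\Tr T$. Let $\mathbb E_a$ denote the uniform average over gauge fields. By (\ref{eq:kill}) and the second property of $\rho$,
\[
f=-\tr\nn\big(g^{(d)}[\varphi_d]\big)=\mathbb E_a\Tr\big((P_a-\tfrac12)g_a^{(d)}[\varphi_d]\big).
\]
By Lemma \ref{lma:kappa}, this form has the periods of $\kappa(P_a)$ for any fixed $a$.
\end{proof}

\subsection{The optimal denominators}

\begin{theorem}\label{thm:main}
Let $N_d$ be the least common denominator of the periods of $[f]/2\pi i$ over all smooth families of invertible states in $d$ dimensions.
\begin{itemize}
\item[(a)] $N_d$ is finite, and $N_d=1$ if and only if $d\le3$.
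\item[(b)] An odd prime $p$ divides $N_d$ if and only if $d\ge2p-2$.
\item[(c)] $v_2(N_d)\le\lceil d/2\rceil+3$, and for odd $p$,
\[
v_p\big((\lfloor d/2\rfloor+1)!\big)\le v_p(N_d)\le\Big\lceil\frac{d+3}{2p-2}\Big\rceil+1 .
\]
In particular, $v_p(N_d)=d/(2p-2)+O(\log d)$.
\end{itemize}
\end{theorem}

\begin{proof}
The family in Theorem \ref{thm:example} has a period $\pm n/\ell!$ with $n$ a power of two. So the odd part of $\ell!$ divides $N_d$. We have $p\le\ell$ exactly when $d\ge2p-2$; in particular $3\mid N_d$ for $d\ge4$. The remaining assertions follow from Corollary \ref{cor:upper}, Theorem \ref{thm:low}, and Legendre's formula for $v_p(\ell!)$.
\end{proof}

\appendix

\section{Homotopy groups of localized families}\label{app:homotopy}

Here $\omega$ is factorized, and $n_j=1-|\Omega_j\rangle\langle\Omega_j|$. The first lemma is a version of an argument in \cite{KSY}. The second is an Eilenberg swindle in an extra dimension, as in \cite{Kubota}.

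\begin{lemma}\label{lma:point}
A pure state $\phi$ with $\phi(n_j)=O(|j|^{-\infty})$ equals $\omega\gamma$ for an LGA $\gamma$ of type $0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the GNS vector of $\phi$, and let $E_r$ project onto the common kernel of the $n_j$ with $|j|>r$. Then
\[
\|(1-E_r)\zeta\|^2\le\sum_{|j|>r}\phi(n_j)=O(r^{-\infty}).
\]
For integers $r\ge r_0$, the vector $\zeta_r=E_r\zeta/\|E_r\zeta\|$ is defined. By irreducibility, the representation is the GNS representation of $\omega$, and $\zeta_r$ differs from its GNS vector $\Omega$ only in the ball of radius $r$.

So $\zeta_{r_0}=e^{y_{r_0}}\Omega$ and $\zeta_r=e^{y_r}\zeta_{r-1}$, where $y_r$ is anti-self-adjoint, is supported in that ball, and has norm $O(r^{-\infty})$. Put $u(s)=\lim_r e^{sy_r}\cdots e^{sy_{r_0}}$. Then $u(1)\Omega=\zeta$. The generator $u^{-1}\dot u$ is a sum of unitary conjugates of the $y_r$, each supported in the corresponding ball. Hence it is almost local.
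\end{proof}

\begin{lemma}\label{lma:swindle}
Let $\psi,\psi'$ be families of type $(k,+)$ over a compact manifold, equal to $\omega$ near a closed subset, possibly empty. Suppose that $\psi\otimes\psi'$ is homotopic to the constant family $\omega$, relative to this subset, by a homotopy of type $(k,+)$. Then, after an enlargement, $\psi$ is relatively homotopic to $\omega$ by a homotopy of type $k$. The same holds for $(k,-)$.
\end{lemma}

\begin{proof}
Use layers $i=0,1,2,\ldots$, which are alternately copies of the systems carrying $\psi$ and $\psi'$. Place site $j$ of layer $i$ at $(j+i\mathbf e_k,i)\in\ZZ^{D+1}$. Start with $\psi$ on layer $0$ and $\omega$ elsewhere. Run the given homotopy backwards on the pairs $(1,2),(3,4),\ldots$, and then forwards on the pairs $(0,1),(2,3),\ldots$. This ends at $\omega$. The connection is uniformly almost local, since paired layers are a bounded distance apart.

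Suppose $(j+i\mathbf e_k,i)$ lies in a sufficiently narrow conical neighborhood of $Z_k$. Then $|x_1(j)|,\ldots,|x_{k-1}(j)|$ and $|x_k(j)+i|$ are at most $\epsilon(|j|+i)$, with $\epsilon$ small. It follows that $i\le3|j|$ and $\dist(j,Z_k^-)\le C\epsilon|j|$. So the connection has type $k$. For $(k,-)$, shift by $-\mathbf e_k$ instead.
\end{proof}

\begin{lemma}\label{lma:line}
Let $k\in\{1,2\}$, and let $\phi=\omega\beta_+=\omega\beta_-^{-1}$, where $\beta_\pm$ are LGAs of types $(k,\pm)$. After an enlargement, $\phi=\omega\gamma$ with $\gamma$ of type $k-1$.
\end{lemma}

\begin{proof}
For $k=1$, the cones $Z_1^\pm$ cover $\RR^D$. Since $\|\alpha_\X(1)(n_j)-n_j\|\le\int_0^1\|\X(s)(n_j)\|ds$, the two expressions for $\phi$ give $\phi(n_j)=O(|j|^{-\infty})$. Lemma \ref{lma:point} applies.

Let $k=2$. Write $\psi\sim\omega$ if, after an enlargement, $\psi$ is obtained from $\omega$ by an LGA of type $1$. The path $(\phi\otimes\omega)\sigma_t$ has both types $(2,\pm)$, so it has type $1$ by Lemma \ref{lma:both}. Hence $(\phi\otimes\omega)\gamma_0=\omega\otimes\phi$ for some $\gamma_0$ of type $1$. Put
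\[
\phi'=\omega\beta_+^{-1},\qquad\Phi=\phi\otimes\phi',\qquad\gamma=(1\otimes\beta_+)\gamma_0(1\otimes\beta_+^{-1}).
\]
Then $\gamma$ has type $1$, and $\Phi\gamma=\omega$.

Let $\bb$ be a $0$-chain of type $1$ generating $\gamma$. Replace each $\bb_j$ by its tracial conditional expectation onto the half-space, $\{x_1>0\}$ or $\{x_1\le0\}$, which contains $j$. The change has type $0$: near $Z_1$ it is small by negligibility, and away from $Z_1$ by almost locality. We obtain LGAs $\gamma_\pm$ of types $(1,\pm)$, supported strictly in the two half-spaces. By (\ref{eq:quot}) and Lemma \ref{lma:types}(b), $\Phi\gamma_-\gamma_+$ is obtained from $\omega$ by an LGA of type $0$. In particular it is a vector state in the GNS representation of $\omega$, and
\begin{equation}\label{eq:small}
\Phi\big(\gamma_-\gamma_+(n_j)\big)=O(|j|^{-\infty}).
\end{equation}

The restriction of $\Phi$ to each half-space therefore generates a type I factor. A tensor product of von Neumann algebras is a type I factor only if both algebras are. So the restrictions of $\phi$ and $\phi'$ dominate positive multiples of pure states, which we call $\vartheta_\pm$ and $\vartheta'_\pm$.

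The observable $\gamma_-\gamma_+(n_j)$ is positive and lies in a single half-space. Hence (\ref{eq:small}) persists for the pure states $\vartheta_\pm\otimes\vartheta'_\pm$ on their half-spaces, and for the pure state $\phi\otimes\vartheta'_-\otimes\vartheta'_+$. By Lemma \ref{lma:point}, $\vartheta_\pm\otimes\vartheta'_\pm$ is obtained from $\omega$ by an LGA of type $(1,\pm)$, and $\phi\otimes\vartheta'_-\otimes\vartheta'_+\sim\omega$. Scaling the generator of an LGA gives a smooth homotopy of the same type. So Lemma \ref{lma:swindle}, applied over a point, gives $\vartheta'_\pm\sim\omega$. Therefore $\phi\sim\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
For $k=0$, only $n=1$ occurs. By parallel transport, a loop is represented by vectors $u_s\Omega$, where the $u_s$ are almost local unitaries, constant near the ends of the interval. After a change of phase, $u_0\Omega=u_1\Omega=\Omega$. Add a qubit at the origin. The vectors
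\[
\cos t\;u_s\Omega\otimes|0\rangle+\sin t\;\Omega\otimes|1\rangle,\qquad0\le t\le\pi/2,
\]
define a free contraction of the loop. It has type $0$, since it is implemented by a rotation of the qubit followed by a controlled $u_s$.

Now let $k\ge1$, and use induction on $k$. Represent an element of $\pi_n(\CX_k)$ by a family $\psi=\omega\beta_+\beta_-$ over a ball $B$, as in Section \ref{sec:reduction}. We claim that, after an enlargement, the family (\ref{eq:phi}) equals $\omega\gamma$ near $\p B$, with $\gamma$ a smooth family of LGAs of type $k-1$. For $n\ge2$, use parallel transport along a null-homotopy, which exists because $\pi_{n-1}(\CX_{k-1})=0$. For $n=1$ we have $k\in\{1,2\}$, and we use Lemma \ref{lma:line} at the two endpoints and parallel transport near them. Extend $\gamma$ to $B$ by cutting off its generator.

Replace $\beta_+$ by $\beta_+\gamma^{-1}$ and $\beta_-$ by $\gamma\beta_-$. Both now fix $\omega$ near $\p B$. The families
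\[
(\omega\otimes\omega)(\beta_\pm\otimes1)\,\sigma_t\,(\beta_\pm^{-1}\otimes1)\,\sigma_t^{-1}
\]
are relative homotopies of type $(k,\pm)$ from the constant family to $\omega\beta_\pm\otimes\omega\beta_\pm^{-1}$. By Lemma \ref{lma:swindle}, both $\omega\beta_+$ and $\omega\beta_-$ are relatively null-homotopic after an enlargement. Composing the null-homotopy of $\omega\beta_+$ with $\beta_-$ deforms $\psi$ to $\omega\beta_-$, relative to $\p B$. Hence $\psi$ is null-homotopic.
\end{proof}

\section{Construction of the one-particle family}\label{app:gauge}

\subsection{Translation-invariant projections}

A smooth projection-valued function on $T^d\times M$, where $T^d$ is the Brillouin torus, defines a translation-invariant family. By Lemma \ref{lma:kappa}, $[\kappa]$ gives a homomorphism $K^0(T^d\times M)\to H^{d+2}(M,i\RR)$, natural in the closed manifold $M$. For $I\subseteq\{1,\ldots,d\}$, let $b_I\in K^{|I|}(T^d)$ be the product of the corresponding generators of $K^1(S^1)$. Write $b$ for the product of all of them.

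\begin{lemma}\label{lma:bloch}
$[\kappa(b\,\xi)]=\pm2\pi i\ch_{d+2}(\xi)$ for all $\xi\in K^d(M)$.
\end{lemma}

\begin{proof}
For each $I$, the map $\xi\mapsto[\kappa(b_I\xi)]$ is natural and additive. So it is a multiple $c_I\ch_{d+2}$ of the Chern character. For $K^0$ this follows from the splitting principle, and for $K^1$ from the description of the primitive classes of the unitary groups. It remains to compute the coefficient of $b$ in one example.

In one dimension, take two orbitals per cell, placed at the points of $\frac12\ZZ$. Let $w(y)$, $y\in\RR$, be a real unit vector which rotates smoothly from each orbital to the next as $y$ passes between them, with $w(y+1)$ the translate of $w(y)$. In $d$ dimensions, take the tensor product of these vectors. For fixed $s\in\RR^d$, the vectors $w(s+x)$, $x\in\ZZ^d$, have disjoint supports.

Let $\pi$ be the tautological rank-one projection over $S^2$, and put $\varpi=\Tr\pi(d\pi)^2$. Define
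\[
\pi_x=|w(s+x)\rangle\langle w(s+x)|\otimes\pi,\qquad P=\sum_x\pi_x .
\]
This is a family over $M=(\RR^d/\ZZ^d)\times S^2$. Its Bloch bundle is the product of the Poincar\'e line bundle and the Hopf bundle. In the expansion of its class in the $b_I$, only the coefficient of $b$ has nonzero $\ch_{d+2}$, and that component integrates to $\pm1$.

For the connection $[P,dP]$, each $\pi_x$ is parallel, and the curvature on the range of $P$ is $\varpi P$. The equations (\ref{eq:MC}) split into blocks on the range and kernel of $P$, and $\kappa$ involves only the first block. Choose a smooth translation-covariant partition of unity $\tau_j$ on $\RR^d$, with compact supports. Consider the Whitney forms
\[
W_{j_0\ldots j_q}=q!\sum_i(-1)^i\tau_{j_i}\,d\tau_{j_0}\wedge\dots\wedge\widehat{d\tau_{j_i}}\wedge\dots\wedge d\tau_{j_q}.
\]
They satisfy $\sum_jW_j=1$ and $\sum_{j_0}W_{j_0j_1\ldots j_q}=dW_{j_1\ldots j_q}$. So, with suitable signs,
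\[
g^{(q)}_{j_0\ldots j_q}=\pm\varpi\wedge\sum_xW_{j_0\ldots j_q}(s+x)\,\pi_x
\]
solves the first block, all brackets being zero. Put $\tau_{(i)}=\sum_{j\in A^d_i}\tau_j$. Then
\[
\int_M\kappa=\pm2\pi i\int_{\RR^d}d!\,d\tau_{(1)}\wedge\dots\wedge d\tau_{(d)}=\pm2\pi i .
\]
The last equality holds because $(\tau_{(0)},\ldots,\tau_{(d)})$ maps $\RR^d$ to the standard simplex, sends the complement of a compact set to its boundary, and has degree $\pm1$.
\end{proof}

\subsection{A twisted vector bundle}

Let $\Delta$ be the simplex whose vertices are the elements of $(\ZZ/2)^d$. Let $Y$ be the finite complex with one cell for each pair consisting of a face of $\Delta$ and a $\ZZ/2$-valued $2$-cocycle $z$ on that face. The cells are glued by restriction of cocycles. Write the points of $Y$ as $(t,z)$, where $t$ denotes barycentric coordinates.

The open sets $U_i=\{t_i>0\}$ cover $Y$. An intersection of them deformation retracts onto the open cells over the corresponding face. Thus all components of all intersections are contractible. The numbers $z_{ijk}$ form a \v Cech cocycle for this cover.

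\begin{lemma}\label{lma:serre}
For some power of two $n$, there are continuous maps $u_{ij}:U_i\cap U_j\to U(n)$ with $u_{ii}=1$ and $u_{ij}u_{jk}=(-1)^{z_{ijk}}u_{ik}$, such that $u_{ij}(t,0)=1$.
\end{lemma}

\begin{proof}
We use Serre's argument for the topological Brauer group \cite{Brauer}. Consider the fibrations
\[
BSU(n)\to B(SU(n)/{\pm1})\to K(\ZZ/2,2),\qquad n=2,4,8,\ldots,
\]
and pass to the limit under $u\mapsto u\oplus u$. The limiting fiber is simply connected, with homotopy groups $\ZZ[\frac12]$ or $0$. The base is $\ZZ[\frac12]$-acyclic, so there is a section. Since $Y$ is finite, the class of $z$ lifts to $B(SU(n)/{\pm1})$ for some $n$.

Lift the transition functions of the resulting bundle to $SU(n)$. Their defect is a sign cocycle cohomologous to $z$, and a change of signs makes it equal to $z$. On the subcomplex $\{z=0\}\cong\Delta$ the $u_{ij}$ define an ordinary bundle, which is trivial. So $u_{ij}(t,0)=v_i(t)v_j(t)^{-1}$ for suitable $v_i$. Replace $u_{ij}(t,z)$ by $v_i(t)^{-1}u_{ij}(t,z)v_j(t)$.
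\end{proof}

\subsection{Proof of Proposition \ref{prop:gauged}}

For $x\in\RR^d$ and $j\in\ZZ^d$, put $t_j(x)=\prod_\mu\max(0,1-|x_\mu-j_\mu|)$. The sites with $t_j(x)>0$ are vertices of one unit cube, so they are distinct modulo $2$. Hence each gauge field defines a point $(t(x),\delta a)\in Y$. Define an operator $Q_a(x)$ on $\ell^2(\ZZ^d)\otimes\CC^n$ by
\[
Q_a(x)_{ij}=\sqrt{t_i(x)t_j(x)}\;(-1)^{a_{ij}}\,u_{ij}(t(x),\delta a),\qquad a_{ii}=0 .
\]
By Lemma \ref{lma:serre}, it is a self-adjoint projection of rank $n$. It is gauge covariant and depends only on the values of $a$ near $x$. Since $Y$ is a finite complex, it is uniformly continuous in $x$, uniformly in $a$.

The class $b\,\xi$ vanishes on $T^d\times\{m_0\}$. So it equals $[\mathsf p]-[\mathsf p_0]$ for a smooth projection $\mathsf p$ on a trivial bundle with fiber $\CC^{N_0}$, equal to a constant $\mathsf p_0$ over $m_0$. Approximate $1-2\mathsf p$ by Fej\'er means on $T^d$. This gives a smooth family of finite-range self-adjoint operators $h_m$ with $h_m^2\ge\frac12$ and $h_{m_0}=1-2\mathsf p_0$. By Lemma \ref{lma:bloch}, its negative spectral projection has $[\kappa]=\pm2\pi i\ch_{d+2}(\xi)$.

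Place $h_m$ on the fine lattice $R^{-1}\ZZ^d$, where $R$ is a large integer. Both $h_m$ and multiplication by $Q_a(x)$ act on
\[
\ell^2(R^{-1}\ZZ^d)\otimes\ell^2(\ZZ^d)\otimes\CC^n\otimes\CC^{N_0}.
\]
Let $\CK$ be the subspace spanned by the pairs $(x,j)$ with $t_j(x)>0$, and regard such a pair as located at $j$. Each site then carries the same finite number of modes, and $\CK$ contains the range of $Q_a$. On $\CK$ put
\[
H_{m,a}=Q_ah_mQ_a+(1-Q_a)h_{m_0}.
\]
This operator is covariant, has finite range, and depends locally on $a$. Since $Q_a$ commutes with $h_{m_0}$, we have $H_{m_0,a}=h_{m_0}$.

By uniform continuity, $\|[Q_a,h_m]\|\to0$ uniformly as $R\to\infty$. Also
\[
(Q_ah_mQ_a)^2\ge\big(\tfrac12-\|[Q_a,h_m]\|^2\big)Q_a .
\]
So $H_{m,a}^2\ge\frac14$ for large $R$. Let $P$ be the negative spectral projection of $H$. The Combes--Thomas estimate and the resolvent identity show that $P$ is a smooth family in $\CR$. At $m_0$ it is on-site and independent of $a$.

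By Lemma \ref{lma:kappa}, it suffices to compute $[\kappa]$ at $a=0$. There $Q_0=JJ^*$, where $J$ is the finite-range isometry $\delta_x\mapsto\delta_x\otimes\sum_j\sqrt{t_j(x)}\,\delta_j$, tensored with the identity on the remaining factors. As $R\to\infty$, the operator $J^*h_mJ$ approaches $h_m\otimes1_n$ in norm. For large $R$, the straight line between them therefore stays invertible. Conjugating a solution by $J$ and grouping the fine sites into unit cubes does not change $\kappa$, and the constant summand on the range of $1-Q_0$ contributes zero. Hence $[\kappa(P_0)]=\pm2\pi i\,n\ch_{d+2}(\xi)$. \qed

\end{document}
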